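\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}

\def\cH{\mathcal{H}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\EE{\mathbb{E}}
\def\wP{\widetilde{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cyl}{cyl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Large genus expansion of cylinder-weighted volumes]{The large genus asymptotic expansion of Masur-Veech volumes weighted by the number of cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We refine the Masur-Veech volume of a stratum of abelian differentials by giving a weight $t$ to each horizontal cylinder of a square-tiled surface. We prove that the refined volume has a complete large genus expansion, uniformly over all strata, their non-hyperelliptic components, and bounded complex $t$. For $t=1$ and large singularities this is the expansion of Sauvaget. The leading term proves the conjecture of Delecroix, Goujard, Zograf and Zorich comparing the cylinders of a random abelian square-tiled surface with the cycles of a random permutation.
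\end{abstract}

\maketitle

\section{Introduction}

\subsection{Masur-Veech volumes}
A {\em profile} is a vector $\mu=(k_1,\ldots,k_n)$ of integers $k_i\geq 2$. We write $N=|\mu|$ for its sum, $n(\mu)=n$ for its length, and $\deg\mu=|\mu|-n(\mu)$. A non-empty profile is {\em admissible} if its degree is an even number $2g-2$. The stratum $\cH(\mu)$ then parametrizes abelian differentials of genus $g$ with labelled zeros of orders $k_i-1$. Its dimension is $N+1$, and $2g-1\leq N\leq 4g-4$.

Let ${\rm ST}(\mu,d)$ be the set of square-tiled surfaces in $\cH(\mu)$ with at most $d$ squares. Surfaces and covers are always counted with weight $1/|{\rm Aut}|$. If $\cyl(S)$ is the number of maximal horizontal cylinders of $S$, we set
\begin{equation}\label{for:def}
v(\mu;t)=2(N+1)\,k_1\cdots k_n\lim_{d\to\infty}\frac{1}{d^{N+1}}\sum_{S\in{\rm ST}(\mu,d)}t^{\cyl(S)}.
\end{equation}
This is a polynomial in $t$ with non-negative coefficients. Its value at $t=1$ is the reduced Masur-Veech volume $v(\mu)=k_1\cdots k_n{\rm Vol}(\mu)$. If $\cC$ is a connected component of the stratum with unlabelled zeros, we define $v(\cC;t)$ by keeping only the surfaces lying over $\cC$.

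\subsection{Large genus analysis}
Aggarwal~\cite{Agg} proved that $v(\mu)$ tends to $4$, and the next term was found in~\cite{CMSZ}. Sauvaget~\cite{Sau} then showed that if all entries of $\mu$ are at least $r$, then $v(\mu)$ is, up to $O(g^{-r})$, a universal $\QQ[\pi^2]$-linear combination of the functions $1/(g^k(N-1)_\ell)$. Here $(x)_\ell=x(x-1)\cdots(x-\ell+1)$. We extend this theorem to all values of $t$, with no condition on the entries.

For $E\subset\{1,\ldots,n\}$ let $\mu_E=(k_i)_{i\in E}$. For an unordered profile $\nu$, possibly empty, let $\binom{\mu}{\nu}$ be the number of sets $E$ with $\mu_E=\nu$. Note that $\binom{\mu}{\nu}N^{-|\nu|}\leq N^{-\deg\nu}$.

\begin{theorem}\label{th:main}
There are polynomials $Q_{\nu,\ell}\in\RR[t]$ such that, for every $r\geq1$,
\begin{equation}\label{for:main}
v(\mu;t)=\binom{N+t-1}{N}\sum_{\deg\nu+\ell<r}\binom{\mu}{\nu}\frac{Q_{\nu,\ell}(t)}{N^{|\nu|+\ell}}+O\left(N^{\re t-1-r}\right),
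\end{equation}
uniformly over all admissible $\mu$ and all $t$ in a bounded subset of $\CC$. Moreover:
\begin{enumerate}
\item[(i)] $Q_{\emptyset,\ell}\in\QQ[\pi^2][t]$, and $Q_{\nu,0}(1)=0$ for $\nu\neq\emptyset$.
\item[(ii)] If $\cC$ is a non-hyperelliptic component, then $v(\cC;t)$ has the same expansion, divided by $2$ when all $k_i$ are odd.
\end{enumerate}
\end{theorem}

If $n_2$ is the number of simple zeros, the expansion begins with
\begin{equation}\label{for:first}
v(\mu;t)=4\binom{N+t-1}{N}\left(1-\frac{(t-1)^2+\pi^2t/6}{N}+\frac{2n_2(t-1)^3}{N^2}\right)+O\left(N^{\re t-3}\right).
\end{equation}
The binomial coefficient is the generating function of the number of cycles of a uniform permutation of $N$ letters. Let $\Pr_\cC(c)=[t^c]v(\cC;t)/v(\cC;1)$ be the probability that a random square-tiled surface in $\cC$ has $c$ cylinders.

\begin{corollary}\label{cor:cyl}
Let $\cC$ range over the non-hyperelliptic components of all strata, and let $d=\dim_\CC\cC$. Uniformly for $t$ in a bounded subset of $\CC$,
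$$
\sum_{c\geq1}\Pr\nolimits_\cC(c)\,t^c=d^{\,t-1}\left(\frac1{\Gamma(t)}+O\Big(\frac1d\Big)\right).
$$
For fixed $A$ and $1\leq c\leq A\log d$, the number $\Pr_\cC(c)$ is $1+O(1/d)$ times the probability that a uniform permutation of $d$ letters has $c$ cycles.
\end{corollary}

\subsection{Comments and related works}
\begin{itemize}
\item Take $t=1$ and all $k_i\geq r$. By (i), only $\nu=\emptyset$ contributes to~\eqref{for:main}, and we recover the theorem of~\cite{Sau} with an expansion depending on $N$ alone. It starts with $4-\frac{2\pi^2}{3(N-1)}+\frac{\pi^4}{18(N-1)_2}$. The second order term displayed in the arXiv version of~\cite{Sau} should be corrected accordingly.
\item The mod-Poisson convergence in Corollary~\ref{cor:cyl} was conjectured by Delecroix, Goujard, Zograf and Zorich in~\cite{DGZZ2}, where they prove its analogue for principal strata of quadratic differentials. We do not treat quadratic differentials. For recent results on their volumes, see~\cite{MP}.
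\item Yakovlev~\cite{Yak} found the generating series of $v(\mu;t)$ for minimal strata. The function $(\pi z/\sin\pi z)^t$ that appears below is already in his formula. The coefficient of $t$ was computed for all strata in~\cite{DGZZ1}. It equals $4\zeta(N+1)/(N+1)$ for minimal strata and $4\zeta(N+1)/(N+2)$ for principal strata, and both values agree with~\eqref{for:first}.
\end{itemize}

The proof in~\cite{Sau} rests on the volume recursion of~\cite{CMSZ}, which does not keep track of cylinders. We return instead to the count of torus covers of~\cite{EO}, with weight $e^{-hd}$ in degree $d$. The volume is its limit at $h=0$, but we analyze it for $h$ of order $1/N$. At that scale it is an average over random partitions, dominated by those with one long row or column. The count is also exponentially close to a polynomial in $h$ that we can bound on a disc of radius of order $1/N$. This lets us carry the expansion to $h=0$ and to complex $t$.

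\section{Discretization of the volumes}

\subsection{Notation}
We put $\varsigma(y)=2\sinh(y/2)$ and $b(y)=y/(e^y-1)$. The letter $C$ denotes constants that may depend on the range of $t$, but not on $\mu$, $h$ or the truncation orders $r$ and $R$. Implied constants may also depend on $r$ and $R$. A quantity is {\em negligible} if it is $O(N^{-r})$ for every $r$. We assume that $N$ is large whenever needed.

For a Laurent series $F$ in $1/x$, we write $F_+$ for its polynomial part and $F_-=F-F_+$. The conjugate of a partition $\lambda$ is $\lambda^\top$. Its {\em Frobenius coordinates} are the positive numbers among $a_i=\lambda_i-i+\frac12$ and $b_i=\lambda^\top_i-i+\frac12$. We set
$$
p_\ell(\lambda)=\sum_i\big(a_i^\ell-(-b_i)^\ell\big),\qquad q_\ell=h^{\ell+1}p_\ell .
$$

\subsection{Cylinder diagrams}
A {\em circulation} on a finite directed graph is a real function on the edges with equal inflow and outflow at every vertex. The next lemma is the pulling triangulation of~\cite{Sta}.

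\begin{lemma}\label{lem:cone}
Suppose that a positive circulation exists. The cone of non-negative circulations can be subdivided into cones, each spanned by simple directed cycles $\gamma_1,\ldots,\gamma_D$ that form a basis of the lattice of integer circulations. The positive circulations in a given translate of this lattice are the disjoint union, over these cones, of sets $\{\sum_i(m_i+\epsilon_i)\gamma_i: m\in\NN^D\}$ with $\epsilon\in[0,1]^D$.
\end{lemma}

\begin{proof}
Choose a simple directed cycle $\gamma$. The cone is subdivided by joining $\gamma$ to the facets that do not contain it. Such a facet is the cone of a subgraph, cut out by a coordinate that equals $1$ on $\gamma$. Thus a basis of its lattice, together with $\gamma$, is a basis of the whole lattice. The first claim follows by induction.

Now subtract a small generic positive circulation from the translated lattice. The points that lie in the cone after this shift are exactly those that were positive, and none lies on a wall. This gives the second claim.
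\end{proof}

We use the Euler-Maclaurin formula in the following form. If $F$ and its derivatives decay exponentially, $\epsilon\in[0,1]$ and $k\geq1$, then
\begin{equation}\label{for:EM}
h\sum_{m\geq0}F(h(m+\epsilon))=\sum_{j<k}\frac{\mathsf B_j(\epsilon)}{j!}h^j\int_0^\infty F^{(j)}+h^k\int_0^\infty\vartheta\, F^{(k)}.
\end{equation}
Here $\mathsf B_j$ is the Bernoulli polynomial, $|\mathsf B_j(\epsilon)|\leq j!$, and $\vartheta$ is a function independent of $F$ with $|\vartheta|\leq1$.

Fix distinct points $\zeta_1,\ldots,\zeta_n\in[0,1)$. Consider the connected covers $S$ of $\CC/\ZZ[i]$ whose only ramification is one point of index $k_j$ over $\zeta_j$ for each $j$. For $h>0$ we set
$$
v_h(\mu;t)=\frac{2\,k_1\cdots k_n}{N!}\,h^{N+1}\sum_S t^{\cyl(S)}e^{-h\deg S}.
$$

\begin{proposition}\label{prop:EM}
Let $0<h\leq1/(11N)$. For $t>0$ we have $v(\mu;t/e)\leq v_h(\mu;t)\leq v(\mu;et)$. There is a polynomial $\Pi_\mu(h,t)$ with $\Pi_\mu(0,t)=v(\mu;t)$ and
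$$
|v_h(\mu;t)-\Pi_\mu(h,t)|\leq2^{-N}v(\mu;C|t|).
$$
It satisfies $|\Pi_\mu(h,t)|\leq2v(\mu;C|t|)$ for all complex $h,t$ with $|h|\leq1/(11N)$.
\end{proposition}

\begin{proof}
A cover consists of $c\leq N$ horizontal cylinders glued along $N$ saddle connections. The gluing pattern, or {\em cylinder diagram}, defines a connected directed graph. Its vertices are the cylinders, and each saddle connection is an edge from the cylinder below it to the cylinder above it. The lengths form a positive circulation, in a space of dimension $D=N-c+1$. The width $w$ of a cylinder is the flow through its vertex.

To obtain the covers with a given diagram, we first choose the lengths. A saddle connection from zero $i$ to zero $j$ must have length $\zeta_j-\zeta_i$ modulo $1$. These differences add up to zero along each boundary circle, so they define a translate of the lattice of integer circulations, and the widths are integers. We then choose, for each cylinder, a positive integer height and one of $w$ twists. The sum over these last choices is $t\,b(hw)/h$ per cylinder.

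By Lemma~\ref{lem:cone}, $v_h(\mu;t)$ is therefore a finite linear combination, with positive constant coefficients, of terms
$$
t^c\,h^D\sum_{m\in\NN^D}F(h(m+\epsilon)),\qquad F(x)=\prod_{\rm cylinders}b(w(x)).
$$
Each $w(x)$ is a sum of distinct coordinates $x_i$, and every coordinate occurs in some $w(x)$. Only $\epsilon$ depends on the $\zeta_i$. The same description with all $\zeta_i=0$ counts square-tiled surfaces. By Karamata's Tauberian theorem, the limit~\eqref{for:def} exists and is the same linear combination of the terms $t^c\int_{\RR_+^D}F$.

We have $|(\log b)'|\leq1$ on $\RR$ and $hD\leq 1$. Hence $F$ varies by a factor at most $e^c$ on a cube of side $h$, which gives the first claim.

For complex $\delta$ with $\sum|\delta_i|\leq1$ we have $|F(x+\delta)|\leq C^cF(x)$. Cauchy's inequality gives $|\partial^\alpha F|\leq j^jC^cF$ for $|\alpha|=j$. If $j\leq N$ and $|h|\leq 1/(11N)$, it follows that
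$$
|h|^j\sum_{|\alpha|=j}|\partial^\alpha F|\leq\big(e|h|(D+j)\big)^jC^cF\leq2^{-j}C^cF.
$$
Apply~\eqref{for:EM} to one variable after another, stopping each term when its total order reaches $N$. The terms of order less than $N$ define $\Pi_\mu$. There is at most one remainder for each $\alpha$ with $|\alpha|=N$. The sums left in it are bounded by integrals at the cost of a factor $e^c$. The last display now gives both estimates.
\end{proof}

\subsection{Character formulas}
Let $t>0$, $\beta_w=t/(e^{hw}-1)$ and $\eta_w=\beta_w/(1+\beta_w)$. For a partition $\mathbf w$, put $\eta_{\mathbf w}=\prod_j\eta_{w_j}$, and let $\mathfrak z(\mathbf w)$ be the order of the centralizer of a permutation of type $\mathbf w$. We define a probability measure on partitions, with expectation $\EE$, and functions $f_k$ by
$$
P(\lambda)=\prod_{w\geq1}(1-\eta_w)\sum_{|\mathbf w|=|\lambda|}\frac{\chi^\lambda(\mathbf w)^2}{\mathfrak z(\mathbf w)}\,\eta_{\mathbf w},\qquad
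f_k(\lambda)=h^k\,(|\lambda|)_k\,\frac{\chi^\lambda(k\text{-cycle})}{\chi^\lambda(1)}.
$$
Conjugation preserves $P$ and multiplies $f_k$ by $(-1)^{k-1}$. We set
$$
M(\mu)=\EE\prod_if_{k_i},\qquad \kappa(\mu)=\frac{|\mu|!}{2h}\,v_h(\mu;t),
$$
with $\kappa(\mu)=0$ if $\mu$ is not admissible.

\begin{proposition}\label{prop:char}
We have $M(\mu)=\sum_\alpha\prod_{E\in\alpha}\kappa(\mu_E)$, where $\alpha$ runs over the set partitions of $\{1,\ldots,n\}$.
\end{proposition}

\begin{proof}
By Frobenius' formula, the number of possibly disconnected covers with horizontal monodromy of type $\mathbf w$ is
$$\sum_\lambda\frac{\chi^\lambda(\mathbf w)^2}{\mathfrak z(\mathbf w)}\prod_i\frac{f_{k_i}(\lambda)}{k_ih^{k_i}}.$$
Sum these numbers with weights $\eta_{\mathbf w}$. The unramified components contribute the factor $\prod(1-\eta_w)^{-1}$. In a ramified component, a cylinder of width $w$ and height $H$ has weight $\eta_w^H$. The heights vary freely, and $\sum_{H\geq1}\eta_w^H=\beta_w=\sum_{H\geq1}te^{-hwH}$. So these components have the total weight used in the definition of $v_h$.
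\end{proof}

Let $\Phi_\lambda(z)=\prod_{i\geq1}(z+i-\frac12)/(z-\lambda_i+i-\frac12)$, so that $\log\Phi_\lambda(z)=\sum_\ell p_\ell z^{-\ell}/\ell$. We set
\begin{equation}\label{for:Psi}
\begin{aligned}
\Psi_k(x;\lambda)&=\frac{\Phi_\lambda(x/h+\frac12)}{\Phi_\lambda(x/h+\frac12-k)}\prod_{j=0}^{k-1}(x-jh)\\
&=\exp\Bigg(-\sum_{\ell\geq1}\frac{q_\ell}{h}\int_{-h/2}^{kh-h/2}\frac{du}{(x-u)^{\ell+1}}\Bigg)\prod_{j=0}^{k-1}(x-jh).
\end{aligned}
\end{equation}
Frobenius' formula for the character of a cycle (see~\cite[\S3]{IO}) reads
\begin{equation}\label{for:Frob}
f_k(\lambda)=-\frac1{kh}[x^{-1}]\,\Psi_k(x;\lambda).
\end{equation}
In particular $hf_k$ is a polynomial in $h$ and the $q_\ell$, and $f_2=h^2p_2$.

Write $\lambda=(a,\rho)$, where $a$ is the first row. The product defining $\Phi_\lambda$ gives $\Psi_k(x-h;\lambda)=\Psi_k(x;\rho)\big(1-\frac{kh}{x-ha}\big)$. Therefore
\begin{equation}\label{for:row}
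f_k(a,\rho)=f_k(\rho)+\Psi_k(x;\rho)_+\big|_{x=ha}.
\end{equation}

\section{The expansion of the discrete volumes}

From now on $1/(24N)\leq h\leq1/(12N)$, unless stated otherwise. In this section $t$ lies in a compact subset of $(0,\infty)$. For a proper subset $E$ of $\{1,\ldots,n\}$ and $m\geq1$, let $\omega_m(E)$ be the mean of $(jh)^m$ over the pairs $(i,j)$ with $i\notin E$ and $0\leq j<k_i$. The goal of the section is the following estimate.

\begin{proposition}\label{prop:main}
For every $r$ there are an integer $R$ and real polynomials $\Theta_\nu$, $|\nu|\leq R$, such that
$$
v_h(\mu;t)=\binom{N+t-1}{N}\sum_{|\mu_E|\leq R}\frac{e^{-\omega_1(E)}}{N^{|\mu_E|}}\,\Theta_{\mu_E}\Big(t,\frac1N,h,\omega_1(E),\omega_2(E),\ldots\Big)+O(N^{-r}).
$$
\end{proposition}

\subsection{Removing the first row}
For an exponentially decreasing complex sequence $\varphi=(\varphi_w)_{w\geq1}$, let $s_\lambda(\varphi)$ be the Schur function with power sums $\varphi_w$. The Schur measure of~\cite{Oko} is
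$$S_\varphi(\lambda)=e^{-\sum_w|\varphi_w|^2/w}\,|s_\lambda(\varphi)|^2.$$
Let the $\varphi_w$ be independent, rotation invariant complex Gaussian variables, with $|\varphi_w|^2$ of mean $w\beta_w$. The mean of $e^{-|\varphi_w|^2/w}|\varphi_w|^{2m}$ is $(1-\eta_w)\,m!\,(w\eta_w)^m$. Expanding $s_\lambda$ in power sums, we find that {\em $P$ is the mean of $S_\varphi$}.

The Jacobi-Trudi determinant defines $s_{(a,\rho)}$, and hence $S_\varphi(a,\rho)$, for every $a\in\ZZ$. Let $\wP(a,\rho)$ be the mean of $S_\varphi(a,\rho)$. Each $s_{(a,\rho)}$ is zero or equal to $\pm s_\lambda$ with $|\lambda|=a+|\rho|$. In the second case $\wP(a,\rho)=P(\lambda)$, and $(a,\lambda)$ determines $\rho$.

Bernstein's identity~\cite[I.5, Ex.~29]{Mac} states that
$$\sum_au^as_{(a,\rho)}(\varphi)=e^{\sum_w\varphi_wu^w/w}s_\rho(\varphi^u),\qquad\varphi^u_w=\varphi_w-u^{-w}.$$
For $0<z<1$, Parseval's formula on the circle $u=e^{hz/2+i\theta}$ gives
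\begin{equation}\label{for:Pars}
\sum_{a\in\ZZ}e^{hza}S_\varphi(a,\rho)=\frac1{1-e^{-hz}}\int_0^{2\pi}\exp\Big(2\re\sum_w\frac{\varsigma(hzw)}we^{iw\theta}\varphi_w\Big)S_{\varphi^u}(\rho)\,\frac{d\theta}{2\pi}.
\end{equation}

Let $\xi_1\geq\xi_2\geq\cdots$ be the Frobenius coordinates of $\lambda$ multiplied by $h$, followed by zeros. Let $T=\sum\xi_j=h|\lambda|$ and $z_j=1-j/N$.

\begin{lemma}\label{lem:tail}
For fixed $J$ and $K$ we have $\EE\big[e^{\xi_1+\cdots+\xi_J}\mathbf 1_{T\leq KN}\big]\leq N^C$. Moreover
$$
\sum_{a,\rho}\wP(a,\rho)\,e^{hz_1a}\big(e^{hz_2\rho_1}+e^{hz_2\rho_1^\top}\big)\leq N^C.
$$
\end{lemma}

\begin{proof}
Remove $J$ rows and then $J$ columns, using~\eqref{for:Pars} with $z=z_j$ at step $j$. Since all terms are non-negative, allowing every $a\in\ZZ$ gives an upper bound. For columns we first conjugate, which multiplies $\varphi_w$ by $(-1)^{w-1}$.

At step $j$, the exponent in~\eqref{for:Pars} is a centered Gaussian variable plus the contribution of the earlier shifts. The variance is $2\sum_w\beta_w\varsigma(hz_jw)^2/w=O(\log N)$. The shift of step $i<j$ contributes at most $2\sum_we^{h(z_j-z_i)w/2}/w=O(\log N)$. Each prefactor is $O(N)$. So the mean of the whole product is at most $N^C$.

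The number of removed boxes is at least $(\xi_1+\cdots+\xi_J)/h$. If $T\leq KN$, replacing the $z_j$ by $1$ costs a bounded factor. This proves the first bound. The second is the same argument with two steps.
\end{proof}

We now take the mean of~\eqref{for:Pars}. By rotation invariance we can set $\theta=0$. The exponential factor then shifts the mean of the Gaussian variables. For every polynomial $F$ in the $q_\ell$ we obtain
\begin{equation}\label{for:tilt}
\sum_{a,\rho}e^{hza}\wP(a,\rho)F(\rho)=\frac{G_h(z)}{1-e^{-hz}}\langle F\rangle_z,\qquad G_h(z)=\exp\sum_{w\geq1}\frac{\beta_w\varsigma(hzw)^2}{w}.
\end{equation}
Here $\langle\cdot\rangle_z$ is defined like $\EE$, except that $\varphi_w$ is translated by $m_z(hw)$, where
$$
m_z(y)=t\,\frac{\varsigma(zy)}{e^y-1}-e^{-zy/2}.
$$

We call a function of $(h,t,z)$ {\em regular} if it has an asymptotic expansion in non-negative powers of $h$, locally uniformly in $0<\re z<2$, with coefficients polynomial in $t$ and holomorphic in $z$.

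\begin{lemma}\label{lem:Wick}
The function $\langle F\rangle_z$ extends holomorphically to $0<\re z<2$. It is $2\pi i/h$-periodic, and bounded by a power of $N$ for $\frac12\leq\re z\leq\frac32$. For fixed polynomials $F_1,\ldots,F_j$ in the $q_\ell$:
\begin{itemize}
\item their joint cumulant under $\EE$ is $h^{j-1}$ times a regular function;
\item their joint cumulant under $\langle\cdot\rangle_z$ differs from it by $h^j$ times a regular function.
\end{itemize}
\end{lemma}

\begin{proof}
We use a Feynman graph expansion, as in~\cite{Dij} and~\cite{GM}. Let $\alpha_{-w}$ be multiplication by the $w$-th power sum and $\alpha_w$ its adjoint, so that $[\alpha_w,\alpha_{-w}]=w$. Let $p_\ell$ act on $s_\lambda$ by $p_\ell(\lambda)$. The boson-fermion correspondence (see~\cite{Oko},~\cite{OP}) gives
\begin{equation}\label{for:boson}
1+\varsigma(y)\sum_{\ell\geq1}\frac{y^\ell}{\ell!}\,p_\ell=[u^0]\exp\Big(\sum_w\frac{\varsigma(wy)}wu^w\alpha_{-w}\Big)\exp\Big(\sum_w\frac{\varsigma(wy)}wu^{-w}\alpha_w\Big).
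\end{equation}
Thus $p_\ell$ is a sum of normally ordered products of $d\leq\ell+1$ operators whose indices add up to zero. The coefficients are polynomials of degree at most $\ell+1-d$ in the indices.

The vector $\sum_\lambda s_\lambda(\varphi)s_\lambda$ is an eigenvector of $\alpha_w$ with eigenvalue $\varphi_w$. By normal ordering and Wick's formula, the cumulant of $p_{\ell_1},\ldots,p_{\ell_j}$ is a finite sum over connected graphs with $j$ vertices. An edge is either a commutator, of weight $w$, or a covariance, of weight $w\beta_w=t\,b(hw)/h$. A leg has weight $m_z(hw)$. The graphs without legs give the cumulant under $\EE$.

Join all legs to one extra vertex. The indices $w$ then range over the positive integer circulations of a directed graph. Commutators follow the order of the operators, so every directed cycle contains a covariance or a leg. Hence the summand is a power of $h$ times a function of the variables $hw$ that is smooth and exponentially decreasing on the closed cone, and polynomial in $h$ and $t$. Lemma~\ref{lem:cone} and~\eqref{for:EM} give an expansion in $h$.

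With $I$ edges and $L$ legs, the summand carries the power $\sum\ell_i+j-I-L$ of $1/h$. The cone has dimension $I-j+1$ if $L=0$, and $I+L-j$ otherwise. This proves both claims on cumulants when $F_i=q_{\ell_i}$. A cumulant of $j$ monomials is a sum of products of cumulants of their factors, over the set partitions of the factors that connect the monomials. The block sizes $j_1,j_2,\ldots$ then satisfy $\sum(j_i-1)\geq j-1$, and the general case follows.

Periodicity follows from~\eqref{for:tilt} by analytic continuation. The polynomial bound follows from $|m_z(y)|\leq Ce^{-y/4}/h$, valid for $y\geq h$ and $\frac12\leq\re z\leq\frac32$.
\end{proof}

\begin{lemma}\label{lem:Watson}
Near $z=1$ we can write
$$\frac{h\,G_h(z)}{1-e^{-hz}}\langle F\rangle_z=\sum_{j\geq0}e_j(F)(1-z)^{j-t},$$
with $e_j(F)$ regular. For $x=ha\in[N/2,2N]$ and every $j_0$,
$$
\sum_\rho\wP(a,\rho)F(\rho)=e^{-x}\Big(\sum_{j<j_0}\frac{e_j(F)}{\Gamma(t-j)}x^{t-1-j}+O(x^{t-1-j_0})\Big).
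$$
\end{lemma}

\begin{proof}
We have
$$
G_h(z)=\Big(\frac{1-e^{-h}}{1-e^{h(z-1)}}\Big)^t\exp\Big(th\sum_{w\geq1}u_z(hw)\Big),\qquad u_z(y)=\frac1y\Big(\frac{\varsigma(zy)^2}{e^y-1}-e^{(z-1)y}+e^{-y}\Big).
$$
For $0<\re z<2$ the function $u_z$ is smooth and exponentially decreasing on $[0,\infty)$. By~\eqref{for:EM}, $(1-z)^tG_h(z)$ is the exponential of $t$ times a regular function independent of $t$. At $h=0$ we get
$$
G(z)=\exp\Big(t\int_0^\infty\frac{\varsigma(zy)^2}{e^y-1}\frac{dy}y\Big)=\prod_{H\geq1}\Big(1-\frac{z^2}{H^2}\Big)^{-t}=\Big(\frac{\pi z}{\sin\pi z}\Big)^t .
$$
So that regular function vanishes at $(h,z)=(0,1)$. With Lemma~\ref{lem:Wick}, this gives the first claim.

Fourier inversion in~\eqref{for:tilt} expresses the sum as
$$\frac1{2\pi i}\int\frac{h\,G_h(z)}{1-e^{-hz}}\langle F\rangle_z\,e^{-zx}dz$$
over one period of the line $\re z=\frac12$. Move the contour to $\re z=\frac32$, leaving a loop around $[1,\frac32]$. Since $\re\varsigma(zy)^2\leq\varsigma(y\re z)^2$, we have $\re u_z(y)\leq Ce^{-y/2}/y$. The new line therefore contributes at most $e^{-3x/2}$ times a power of $N$. Hankel's formula and Watson's lemma applied to the loop give the expansion.
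\end{proof}

\subsection{A priori bounds}
Under $P$, the size $|\lambda|$ has the law of $|\mathbf w|$, where the multiplicities of $\mathbf w$ are independent geometric variables. For $\epsilon=1/(2+2t)$ this gives
$$\EE e^{\epsilon T}=\prod_w\big(1-\beta_w(e^{\epsilon hw}-1)\big)^{-1}\leq e^{CN}.$$
We can thus fix an integer $K\geq1$ with
\begin{equation}\label{for:K}
\EE\big[(T^N/N!+e^{2N})\mathbf 1_{T>KN}\big]\leq e^{-N}.
\end{equation}

\begin{lemma}\label{lem:char}
Let $U^2=\sum\xi_j^2$. If $T\leq KN$ and $2\leq k\leq N$, then $|f_k(\lambda)|\leq(U^2+CN)^{k/2}$.
\end{lemma}

\begin{proof}
We have $kh\leq1$, $q_1\leq K$, and $|q_\ell|\leq hU^\ell$ for $\ell\geq2$. In~\eqref{for:Psi}, majorize coefficientwise $x-jh$ by $x+1$ and $1/(x-u)$ by $1/(x-1)$. A translation of $x$ does not change the coefficient of $x^{-1}$. With $Y(x)=(x+2)e^{K/x^2}$, we obtain
$$
|f_k|\leq\frac1{kh}[x^{-1}]\,Y(x)^ke^{kh/(x-U)}=\frac{[x^{-1}]Y^k}{kh}+\sum_{j\geq0}\frac{(kh)^j}{j!\,(j+1)!}\,\partial^j(Y^k)_+(U).
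$$
The coefficients of $Y$ are non-negative, so this is at most $Y(1)^k/h+Y(U+1)^k$. Since $k\geq2$, it is at most $\big(C/h+(U+C)^2\big)^{k/2}$. We conclude with $U\leq KN$.
\end{proof}

We say that $a$ is {\em central} if $|ha-N|\leq N^{2/3}$. Let $\cG$ be the set of partitions $(a,\rho)$ with $a$ central and
$$
h|\rho|\leq KN,\qquad h\rho_1\leq N^{1/10},\qquad h\rho_1^\top\leq N^{1/10},\qquad|f_2(\rho)|\leq N^{2/3}.
$$

\begin{lemma}\label{lem:loc}
The following estimates hold.
\begin{enumerate}
\item[(a)] $v(\mu;t)\leq CN^C$ for all admissible $\mu$.
\item[(b)] The sum of $e^{ha}\wP(a,\rho)$ over the pairs $(a,\rho)\notin\cG$ with $a$ central is negligible.
\item[(c)] If $\mu_I$ is admissible, then $\big(M(\mu_I)-2\sum_{\lambda\in\cG}P(\lambda)\prod_{i\in I}f_{k_i}(\lambda)\big)/N!$ is negligible, uniformly in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W=\prod_{i\in I}|f_{k_i}|$. The event $T>KN$ contributes negligibly to $\EE W/N!$, by~\eqref{for:K} and the trivial bound $|f_k|\leq T^k$. So assume that $T\leq KN$.

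If $\xi_1\leq N/(10K)$, then $U^2\leq\xi_1T\leq N^2/10$. Lemma~\ref{lem:char} gives $W\leq(N/3)^N$, and $W/N!$ is negligible. Otherwise put $J=20K^2$ and $\xi'=\xi_2+\cdots+\xi_{J+1}$. Then
$$U^2\leq\xi_1^2+\xi_1\xi'+\xi'T/J\leq\xi_1^2+\tfrac32\xi_1\xi',$$
and Lemma~\ref{lem:char} gives
\begin{equation}\label{for:W}
W\leq\big(\xi_1+\tfrac34\xi'+C\big)^N\leq N!\,e^{\xi_1+3\xi'/4+C}.
\end{equation}

(a) By~\eqref{for:W} and Lemma~\ref{lem:tail}, $M(\mu)\leq N^CN!$. All terms in Proposition~\ref{prop:char} are non-negative, so $\kappa(\mu)\leq M(\mu)$. Apply this with $et$ in place of $t$, and use Proposition~\ref{prop:EM}.

(b) The pairs with $h|\rho|>KN$ are handled by~\eqref{for:K}. Those with $h\rho_1$ or $h\rho_1^\top$ larger than $N^{1/10}$ are handled by Lemma~\ref{lem:tail}. By Lemma~\ref{lem:Wick}, each cumulant of $f_2=q_2/h$ under $\langle\cdot\rangle_{z_1}$ is $O(N)$. The first one is $O(1)$, because $\EE f_2=0$. Hence $\langle f_2^{2j}\rangle_{z_1}=O(N^j)$ for fixed $j$. By~\eqref{for:tilt} and Markov's inequality, the pairs with $|f_2|>N^{2/3}$ contribute $O(N^{C-j/3})$ for every $j$.

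(c) By conjugation we may restrict to partitions $(a,\rho)$ with $\xi_1=h(a-\frac12)$. The event $\xi'>N^{1/20}$ contributes negligibly, by~\eqref{for:W} and Lemma~\ref{lem:tail}. If $\xi'\leq N^{1/20}$ and $a$ is not central, the second inequality in~\eqref{for:W} improves by a factor $\exp(-N^{1/3}/C)$. Finally let $\mathcal B$ be the event that $T\leq KN$, $a$ is central and $(a,\rho)\notin\cG$. H\"older's inequality gives
$$
\EE\big[e^{\xi_1+3\xi'/4}\mathbf 1_{\mathcal B}\big]\leq\EE\big[e^{\xi_1+\xi'}\mathbf 1_{\mathcal B}\big]^{3/4}\,\EE\big[e^{\xi_1}\mathbf 1_{\mathcal B}\big]^{1/4},
$$
which is negligible by Lemma~\ref{lem:tail} and (b).
\end{proof}

\subsection{Splitting off the small zeros}
Let $M^*(\mu)=\sum_\alpha\prod_{E\in\alpha}(-\kappa(\mu_E))$, with $M^*(\emptyset)=1$. It vanishes if $\deg\mu$ is odd.

\begin{lemma}\label{lem:conn}
For every $R$,
$$
\kappa(\mu)=\sum_{|\mu_E|\leq R}M^*(\mu_E)M(\mu_{E^c})+O\big(N^{C-R/8}N!\big).
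$$
This remains true if the $\kappa(\mu_E)$ are replaced by any numbers of at most the same modulus, with $M$ and $M^*$ defined from them by the same sums over set partitions.
\end{lemma}

\begin{proof}
Expand the sum over set partitions $\alpha$. The coefficient of $\prod_{E\in\alpha}\kappa(\mu_E)$ is $\sum(-1)^{\#\alpha'}$, where $\alpha'$ runs over the families of blocks whose entries $k_i$ have total at most $R$. If some block has $|\mu_E|\geq N-R$, this coefficient is $1$ for the trivial partition and $0$ otherwise. For any other partition with $m$ blocks it is at most $2^m$ in modulus.

For such a partition, let $N_i$, $n_i$ and $d_i=N_i-n_i$ be the sums, lengths and degrees of the blocks, with $d_1$ maximal. Put $d=2g-2\geq N/2$. We may assume that all blocks are admissible. Then $2\leq d_i\leq d/2$ for $i\geq2$, and $d_2+\cdots+d_m\geq R/2$. By Proposition~\ref{prop:EM} and Lemma~\ref{lem:loc}(a), block $i$ has weight at most $CN\,N_i^CN_i!$.

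Given the $d_i$, there are at most $d_2\cdots d_m$ choices for the $n_i$, and then at most $n!/\prod n_i!$ partitions. Vandermonde's inequality for multinomial coefficients and Stirling's formula give
$$
\frac{n!}{\prod n_i!}\cdot\frac{\prod N_i!}{N!}\leq\frac{\prod d_i!}{d!}\leq\prod_{i\geq2}Cd_i\Big(\frac{d_i}d\Big)^{d_i}.
$$
Since $N(j/d)^j\leq2j(j/d)^{j/2}$ for $2\leq j\leq d$, the error is at most
$$
N^CN!\sum_{m\geq2}\ \sum_{d_2,\ldots,d_m}\ \prod_{i\geq2}Cd_i^C\Big(\frac{d_i}d\Big)^{d_i/2}.
$$
In the range of the sum, $\prod_{i\geq2}(d_i/d)^{d_i/4}=O(N^{-R/8})$. This is clear if all these $d_i$ are at most $R$, and otherwise a single factor suffices. The remaining sum is bounded, because $\sum_{2\leq j\leq d/2}j^C(j/d)^{j/4}$ tends to $0$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:main}]
\leavevmode

\noindent\underline{\em Reduction to bounded sets $E$.} Let $(a,\rho)\in\cG$ and $x=ha$. By~\eqref{for:row}, $f_k(a,\rho)=A_k+B_k$, where
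$$
A_k=\Psi_k(x;\rho),\qquad B_k=f_k(\rho)-\Psi_k(x;\rho)_-.
$$
On $\cG$ we have $|q_\ell(\rho)|\leq KN^{(\ell-1)/10}$. By~\eqref{for:Psi} and Cauchy's inequality on the circle of radius $3N^{1/10}$, the coefficient of $x^{-j}$ in $\Psi_k$ is at most $(CN^{1/10})^{k+j}$. Therefore
$$
A_k=x^ke^{O(k/N)},\qquad|B_k|\leq N(CN^{1/10})^{k+1},\qquad|B_2|\leq2N^{2/3}.
$$
This gives the first of the two bounds
$$
\sum_iN^{k_i/6}\frac{|B_{k_i}|}{|A_{k_i}|}=O(1),\qquad\sum_{|\mu_E|\leq R}N^{|\mu_E|/6}\frac{|M^*(\mu_E)|}{\prod_{i\in E}|A_{k_i}|}=O(1).
$$
For the second, note that an admissible block $\nu$ can be chosen in at most $N^{n(\nu)}$ ways, has $\kappa(\nu)=O(N)$, and satisfies $1+n(\nu)\leq5|\nu|/6$.

Insert Lemma~\ref{lem:loc}(c) in Lemma~\ref{lem:conn} and expand the products of the $A_k+B_k$. By the two bounds, we can drop the terms in which the entries carrying no factor $A_k$ have total more than $R$. Since $\sum_\cG P\,x^N\leq N^CN!$, we obtain
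\begin{equation}\label{for:split}
v_h(\mu;t)=\frac{4h}{N!}\sum_{|\mu_E|\leq R}\ \sum_{(a,\rho)\in\cG}\wP(a,\rho)\,D_{\mu_E}\prod_{i\notin E}A_{k_i}+O(N^{C-R/8}),
\end{equation}
where
$$D_{\mu_E}=\sum_{E'\subset E}M^*(\mu_{E\setminus E'})\prod_{i\in E'}B_{k_i}.$$
We fix $R$ so that the error is $O(N^{-r})$.

\medskip
\noindent\underline{\em Cancellation of the poles in $h$.} Regard $D_{\mu_E}$ as a series in $1/x$. We claim that for every polynomial $F$ in the $q_\ell$, the coefficients of $\langle FD_{\mu_E}\rangle_z$ are regular. Indeed, by Proposition~\ref{prop:char}, this expectation is the coefficient of $u_0\prod_{i\in E}u_i$ in
\begin{equation}\label{for:ratio}
\Big\langle\exp\Big(u_0F+\sum_{i\in E}u_iB_{k_i}\Big)\Big\rangle_z\Big/\ \EE\exp\Big(\sum_{i\in E}u_if_{k_i}\Big).
\end{equation}
By Lemma~\ref{lem:Wick}, the logarithms of the numerator and of the denominator have coefficients equal to $1/h$ times regular functions. Their terms in $1/h$ agree, because the polynomials $hF$ and $hB_k$ reduce modulo $h$ to $0$ and $hf_k$. This proves the claim.

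\medskip
\noindent\underline{\em Summation.} Put $N'=N-|\mu_E|$ and $\omega_m=\omega_m(E)$. Since $\Psi_k(x)=\prod_{j<k}\Psi_1(x-jh)$, formula~\eqref{for:Psi} gives
\begin{equation}\label{for:A}
\prod_{i\notin E}A_{k_i}=x^{N'}e^{-\omega_1}\exp\Big(\omega_1\Big(1-\frac{N'}x\Big)-\frac{N'}x\sum_{\ell\geq1}\frac{\widetilde q_\ell}{x^\ell}\Big).
\end{equation}
Here $\widetilde q_\ell$ is a universal polynomial in $h$, the $\omega_m$ and the $q_j$. It reduces to $q_\ell$ when $h$ and the $\omega_m$ vanish. On $\cG$ we have $|\widetilde q_\ell|\leq(CN^{1/10})^\ell$, and the argument of the last exponential is $O(N^{-1/3})$.

Up to an error smaller than any chosen power of $1/N$, we can thus truncate this exponential to a polynomial in $N'/x$, $1/x$, $h$, the $\omega_m$ and the $q_\ell$. We truncate the series $D_{\mu_E}$ in the same way. The sum in~\eqref{for:split} can then be extended to all pairs with $a$ central. The error is negligible by the Cauchy-Schwarz inequality, Lemma~\ref{lem:loc}(b), and~\eqref{for:tilt} at $z=z_1$.

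We sum over $\rho$ with Lemma~\ref{lem:Watson}. By the claim, the resulting coefficients are regular, so they can be replaced by polynomials in $t$ and $h$. To sum over $a$, note that for bounded real $s$,
$$
h\sum_{a\ {\rm central}}x^{N+s-1}e^{-x}=\Gamma(N+s)
$$
with negligible relative error, by~\eqref{for:EM}. Finally,
$$
\frac{\Gamma(N+t-\ell)}{N!\,\Gamma(t-j)}=\binom{N+t-1}N\frac{(t-1)_j}{(N+t-1)_\ell}.
$$
Every power of $N'$ in~\eqref{for:A} comes with a power of $1/x$, so the contribution of $E$ starts at order $N^{-|\mu_E|}$. Expanding in $1/N$ proves the proposition.
\end{proof}

\section{Computing the asymptotic expansion by extrapolation}

\subsection{The two constants theorem}
We use the following classical fact. Fix an open disc, a segment in it, and a compact subset of it. There is $\theta>0$ such that a holomorphic function bounded by $A$ on the disc, and by $\epsilon A$ on the segment with $\epsilon\leq1$, is bounded by $\epsilon^\theta A$ on the compact subset.

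\begin{proof}[Proof of formula~\eqref{for:main}]
Fix a disc $\Delta$ containing $[1,2]$ and the closure of the given bounded set. Let $\Theta(h,t)$ be the main term of Proposition~\ref{prop:main} at a large order $r'$. It is an entire function of $(h,t)$.

For complex $h$ with $|h|\leq1/(11N)$ we have $|\omega_m(E)|\leq1$. Also $\binom\mu\nu\leq N^{|\nu|}$. Hence $\Theta=O(N^C)$ for these $h$ and for $t\in\Delta$, with $C$ independent of $r'$. The same bound holds for $\Pi_\mu$, by Proposition~\ref{prop:EM} and Lemma~\ref{lem:loc}(a).

On the other hand, Propositions~\ref{prop:EM} and~\ref{prop:main} give $\Pi_\mu-\Theta=O(N^{-r'})$ for $Nh\in[\frac1{24},\frac1{12}]$ and $t\in[1,2]$. Apply the two constants theorem in the variable $Nh$, and then in $t$. On the given bounded set we get
$$
v(\mu;t)=\Pi_\mu(0,t)=\Theta(0,t)+O(N^{C-\theta r'}),
$$
with $\theta>0$ independent of $r'$.

At $h=0$ all the $\omega_m(E)$ vanish. So the term $E$ of $\Theta(0,t)$ depends only on $t$, $N$ and $\mu_E$. It is a truncation of the series~\eqref{for:Q} below, which does not depend on $r'$. Take $r'$ large. Since $\binom{N+t-1}N=O(N^{\re t-1})$, the terms with $\deg\nu+\ell\geq r$ can be moved into the error.
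\end{proof}

\subsection{Computation of the coefficients of the expansion~\eqref{for:main}}
For an unordered profile $\nu$, put $N'=N-|\nu|$ and define $e_{\nu,j}(x)$ by
$$
\frac{G(z)}z\,\lim_{h\to0}\Big\langle D_\nu\exp\Big(-N'\sum_{\ell\geq1}\frac{q_\ell}{x^{\ell+1}}\Big)\Big\rangle_z=\sum_{j\geq0}e_{\nu,j}(x)(1-z)^{j-t}.
$$
The limit is taken coefficientwise in $1/x$. The proof of Proposition~\ref{prop:main} gives the identity of formal series
\begin{equation}\label{for:Q}
\binom{N+t-1}N\sum_{\ell\geq0}\frac{Q_{\nu,\ell}(t)}{N^{|\nu|+\ell}}=\frac4{N!}\sum_{j\geq0}\int_0^\infty e_{\nu,j}(x)\,\frac{x^{N'+t-1-j}}{\Gamma(t-j)}\,e^{-x}dx,
\end{equation}
where each monomial is integrated separately.

For $\nu=\emptyset$, Lemma~\ref{lem:Wick} shows that the limit amounts to replacing $q_\ell$ by $\lim\EE q_\ell$. By~\eqref{for:boson}, this number is $\ell!\,[z^{\ell+1}]G(z)$. Thus $Q_{\emptyset,\ell}\in\QQ[\pi^2][t]$. We have $\lim\EE q_1=\pi^2t/6$, and
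$$G(z)/z=(1-z)^{-t}\big(1-(t-1)(1-z)+\cdots\big).$$
Hence $Q_{\emptyset,0}=4$ and $Q_{\emptyset,1}=-4(t-1)^2-2\pi^2t/3$.

In general, $Q_{\nu,0}$ is $4$ times the constant term in $1/x$ of $\lim\langle D_\nu\rangle_1$. Now $m_1(y)=(t-1)e^{-y/2}$. For $t=1$ we therefore have $\langle\cdot\rangle_1=\EE$, and~\eqref{for:ratio} gives $Q_{\nu,0}(1)=0$ for $\nu\neq\emptyset$. This proves (i).

By~\eqref{for:boson}, $p_2=\sum_{i,j\geq1}(\alpha_{-i}\alpha_{-j}\alpha_{i+j}+\alpha_{-i-j}\alpha_i\alpha_j)$. It follows that
$$
Q_{(2),0}=8\int_0^\infty\!\!\int_0^\infty m_1(y)\,m_1(y')\,m_1(y+y')\,dy\,dy'=8(t-1)^3,
$$
which completes the proof of~\eqref{for:first}.

\subsection{Connected components}
By~\cite{KZ}, a stratum of genus at least $4$ has exactly one non-hyperelliptic component if some $k_i$ is even. If all $k_i$ are odd it has two, distinguished by the spin parity. Hyperelliptic components have volume $O(\pi^{2g}/(2g)!)$ by~\cite{AEZ}. As $\cyl(S)\leq N$, their contribution to $v(\mu;t)$ is negligible. Part (ii) of Theorem~\ref{th:main} is therefore a consequence of the next statement.

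\begin{proposition}
Suppose that all $k_i$ are odd, and define $v^-(\mu;t)$ by inserting the sign $(-1)^{{\rm parity}(S)}$ in~\eqref{for:def}. Then $v^-(\mu;t)$ is negligible, uniformly for bounded $t\in\CC$.
\end{proposition}

\begin{proof}
A cover of degree $d$ is given by permutations with $[\sigma,\tau]\gamma_1\cdots\gamma_n=1$, where $\gamma_i$ is a $k_i$-cycle and $\sigma$ is the horizontal monodromy. Lift them to a double cover $\widetilde{\mathfrak S}_d$ in which lifts of disjoint transpositions anticommute, choosing $\widetilde\gamma_i$ of odd order. Serre's formula~\cite{Ser} (see also~\cite{EOP}) states that $(-1)^{\rm parity}$ equals $[\widetilde\sigma,\widetilde\tau]\widetilde\gamma_1\cdots\widetilde\gamma_n$ times a sign depending only on $d$, $\mu$ and the signatures of $\sigma$ and $\tau$.

\medskip
\noindent\underline{\em Estimating the spin characters.} There is $\delta<1$ such that $|\chi(\widetilde\gamma)|\leq\delta^k\chi(1)$ for every $d\geq4$, every spin character $\chi$ and every cycle $\gamma$ of odd length $k\geq3$. By restriction, it suffices to check this for $d=\max(k,4)$ and irreducible $\chi$.

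For large $k$, the centralizer bound gives $|\chi(\widetilde\gamma)|^2\leq2k$, while the anticommuting lifts force $\chi(1)\geq2^{\lfloor k/4\rfloor}$. For each remaining $k$ the ratio is less than $1$. Otherwise all lifts of even permutations would act by scalars, whereas the lifts of $(12)(34)$ and $(13)(24)$ anticommute.

\medskip
\noindent\underline{\em Estimating the signed count.} Give the twisted group algebra the inner product for which lifts of distinct permutations are orthonormal. Let $Z=\prod_i\sum_{\gamma_i}\widetilde\gamma_i$. This element is central, and for $d\geq 4$ its operator norm satisfies $\|Z\|\leq(\delta d)^N/(k_1\cdots k_n)$.

For fixed $\sigma$ and $\tau$, the signed number of choices of the $\gamma_i$ is $\pm\langle Z\widetilde\sigma,\widetilde\tau\widetilde\sigma\widetilde\tau^{-1}\rangle$. Averaging over conjugation by even permutations is an orthogonal projection that commutes with $Z$. It maps a lift of a permutation of type $\mathbf w$ to a vector of squared norm at most $2\mathfrak z(\mathbf w)/d!$. Sum over $\tau$ of each signature and over $\sigma$, and divide by $d!$. We find that the signed number of covers with horizontal monodromy $\mathbf w$ is at most $2\|Z\|$ in modulus.

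The parity is additive over components, is odd for a torus, and depends only on the cylinder diagram. So Propositions~\ref{prop:EM} and~\ref{prop:char} have signed versions: the polynomial approximation holds with the same majorants, and unramified components now contribute $\prod(1-\eta_w)$. Let $M^-(\mu)$ be the signed analogue of $M(\mu)$. Covers of degree $3$ give a bounded term, and we get
$$
|M^-(\mu)|\leq\prod_w(1-\eta_w)^{-1}\Big(C+2\delta^N\sum_{\mathbf w}\eta_{\mathbf w}(h|\mathbf w|)^N\Big)\leq C\delta^{N/2}N!\prod_w\big(1-\eta_we^{\sqrt\delta hw}\big)^{-2}
$$
for $0<t\leq\frac12$. The logarithm of the last product is at most
$$
48N\int_0^\infty\log\Big(1+\frac{2te^{\sqrt\delta y}}{e^y-1}\Big)dy,
$$
and this integral tends to $0$ with $t$.

On a fixed segment of small positive values of $t$, the ratio $M^-(\mu)/N!$ is thus exponentially small. The same holds for $M^-(\mu_{E^c})/N!$ when $|\mu_E|$ is bounded. By Lemma~\ref{lem:conn}, the signed discrete volume is negligible on that segment. The two constants theorem, applied in $Nh$ and then in $t$, gives the result.
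\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyl}]
Here $d=N+1$. Dividing the expansion of $v(\cC;t)$ by its value at $t=1$ gives
$$
\sum_c\Pr\nolimits_\cC(c)\,t^c=\binom{d+t-1}d+O(d^{\re t-2}),
$$
which implies the first claim.

The error vanishes at $t=0$. By the maximum principle it equals $t\,d^{\,t-2}\epsilon(t)$, with $\epsilon$ holomorphic and uniformly bounded on every disc. By Cauchy's formula on the circle $|t|=c/\log d$, its coefficient of $t^c$ is $O\big(d^{-2}(\log d)^{c-1}/(c-1)!\big)$. For $c\leq A\log d$, the probability that a uniform permutation has $c$ cycles is at least a positive constant times $d^{-1}(\log d)^{c-1}/(c-1)!$, by~\cite{Hwa}. The second claim follows.
\end{proof}

\end{document}
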